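# The homotopy type of the space of gapped spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every on-site dimension $d\ge2$, the space of translation-invariant finite-range spin chains with a unique gapped ground state has the weak homotopy type $K(\mathbb Z,2)\times K(\mathbb Z,3)$. With a compact Lie symmetry $G$ and a large enough on-site representation, families over $X$ are classified by $H^2_G(X;\mathbb Z)\times H^3_G(X;\mathbb Z)$. We assume neither frustration-freeness nor a matrix product form, and our homotopies keep finite range and translation invariance. We also prove that every such gap is stable under perturbations. Combined with the recent Haldane gap theorems, this joins the spin-1 Heisenberg chain to the AKLT chain by a symmetric gapped path.

## 1. Results

Let $\mathcal H=\mathbb C^d$ with $d\ge2$. Let $\mathcal A$ be the quasi-local algebra of the chain $\mathbb Z$, $\mathcal A_Y$ the subalgebra of a region $Y$, and $\theta$ the shift.

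Call a nonincreasing function $f\ge0$ *fast* if $f(n)\le Ce^{-n^\alpha}$ for some $C,\alpha>0$. An element $a\in\mathcal A$ is *$f$-localized* if $\|a\|\le f(0)$ and $\operatorname{dist}(a,\mathcal A_{[-n,n]})\le f(n)$ for all $n$. An *interaction* is a self-adjoint $h$ that is $f$-localized for some fast $f$. It stands for $H=\sum_x\theta^x(h)$.

A state $\omega$ is a *ground state* if $\omega(a^*[H,a])\ge0$ for all local $a$. It is *gapped*, with gap $\gamma>0$, if for all local $a$
$$\omega(a^*[H,a])\ge\gamma\big(\omega(a^*a)-|\omega(a)|^2\big).\tag{1}$$

Let $\mathcal G$ be the set of finite-range interactions that have exactly one ground state, which is gapped. It is topologized as a subset of $\varinjlim\mathcal A_{[-R,R]}$.

Let a compact Lie group $G$ act unitarily on $\mathcal H$, and hence on $\mathcal G$. Call a representation $E$ of a compact group *ample* if every finite-dimensional representation embeds in $E^{\otimes n}$ for all large $n$. A class $c\in H^2_G(X;\mathbb Z)$ is the Chern class of an equivariant line bundle $L$. Call $c$ *ample* if $L_x^*\otimes\mathcal H$ is an ample representation of the stabilizer $G_x$ for every $x$.

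**Theorem A (classification).** For finite $G$-CW complexes $X$ there is a natural map
$$(c,\delta):[X,\mathcal G]^G\longrightarrow H^2_G(X;\mathbb Z)\times H^3_G(X;\mathbb Z).$$
Every pair $(c,\delta)$ with $c$ ample has exactly one preimage.

**Theorem B (uniqueness and stability).** Suppose a finite-range $h$ has exactly one translation-invariant ground state, and this state is gapped. Then $h$ has no other ground state. Moreover, for each fast $f$ there are $\epsilon_0,\gamma'>0$ such that $h+v$ has a unique ground state, with gap $\gamma'$, whenever $v=v^*$ is $f$-localized and $\|v\|<\epsilon_0$.

**Corollary 1.** $\mathcal G$ is weakly equivalent to $K(\mathbb Z,2)\times K(\mathbb Z,3)$. In particular, any two elements of $\mathcal G$ are joined by a uniformly gapped path of bounded range.

**Corollary 2.** If $G$ is finite and no $g\neq1$ acts as a scalar, then $(c,\delta)$ is a bijection. For any compact Lie group, it becomes a bijection in the limit over enlargements of $\mathcal H$, that is, when ancillas are allowed.

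When $G$ acts trivially on a connected $X$, the Künneth formula turns the target into
$$\widehat G\ \oplus\ H^2(X;\mathbb Z)\ \oplus\ H^3(BG;\mathbb Z)\ \oplus\ H^1(X;\widehat G)\ \oplus\ H^3(X;\mathbb Z).$$
These are the groups of the charge per site, the Chern class per site, the SPT index, the Thouless invariant of [GSSV], and the higher Berry class [KS].

**Corollary 3.** For each integer spin $S\geq1$, the $SO(3)$-invariant part of $\mathcal G$ has exactly two path components. Given the results of [OAI, T1, T2] quoted in §9, the spin-1 antiferromagnetic Heisenberg chain has a unique infinite-volume ground state, its gap is stable, and it lies in the component of the AKLT chain.

### Previous results

- **Matrix product states (MPS).** Their phases were classified in [CGW, SPC], and translation-invariant paths between frustration-free chains were built in [BO, O1]. Motivated by a conjecture of Kitaev, Spiegel et al. [S+] showed that a space of injective MPS of unbounded physical dimension is a $K(\mathbb Z,2)\times K(\mathbb Z,3)$. Goller, Singh, Spiegel and Venuti [GSSV] constructed the $H^1(X;\widehat G)$ invariant on its symmetric subspace, without proving completeness.
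- **General chains.** Ogata constructed the SPT index [O2]. Invertible states and their loops were classified in [KSY, BDFJ]. Kubota [Ku] obtained $K(\mathbb Z,3)$ for invertible almost local Hamiltonians with an unbounded supply of ancillas, and treated on-site symmetry. With translation symmetry, he proved that an assembly map is split injective. De Roeck, Fraas and Carvalho [DFC] proved that gapped ground states of finite-range chains are short-range entangled. The completeness results in this list use deformations of infinite range that need not be translation invariant.
- **Stability.** The standard theorems [BHM, MZ] assume frustration-freeness and local topological order.
- **The Heisenberg chain.** Tasaki [T1] proved uniqueness among translation-invariant ground states. Uniqueness among all ground states is left open in [T1, T2].

Sections 2–5 identify phases of Hamiltonians with homotopy classes of families of strongly clustering states. Sections 6–9 classify the latter.

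## 2. Tame states

For a translation-invariant state $\omega$, let $\beta_\omega(n)$ be the norm of $\omega-\omega|_{\le0}\otimes\omega|_{>n}$ on $\mathcal A_{\le0}\otimes\mathcal A_{>n}$. Call $\omega$ *tame* if it is pure and $\beta_\omega$ is fast. A *tame family* is a weak\*-continuous family of tame states over a compact metric space, with a common fast bound $\beta$.

An interaction $h$ is *good for* a tame state $\omega$ if (1) holds and $\omega$ is the only translation-invariant state $\varphi$ minimizing $\varphi(h)$. The interactions good for $\omega$ form a convex set.

We use three known facts.

**(F1)** [NSY] An $f$-localized interaction generates a dynamics $\tau_t$, with the local algebra as a core. For $a\in\mathcal A_{[-l,l]}$,
$$\operatorname{dist}(\tau_t(a),\mathcal A_{[-l-n,l+n]})\le C(l+1)\|a\|e^{C|t|-n^\alpha},$$
where $C,\alpha$ depend only on $f$. The same holds for matrices over $\mathcal A$. On $f$-localized interactions, $\tau_t(a)$ is norm-continuous in $h$.

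**(F2)** [BKR] For finite-range $h$, the translation-invariant ground states are the translation-invariant minimizers of $\varphi(h)$.

**(F3)** [DFC, §3], building on Hastings' area law: a gapped ground state of a finite-range chain is pure, and $\beta_\omega(n)\le Ce^{-cn}$.

So every $h$ as in Theorem B is good. This includes every $h\in\mathcal G$.

Let $\omega$ be tame, with fast bound $\beta$. Since $\beta\to0$, it has the split property ([Ma]; see also [DFC, §3]). Its GNS vector $\Omega$ lies in $\mathcal K_-\otimes\mathcal K$, where the two half-chains act irreducibly. Write $\pi$ for the representation of $\mathcal A_{>0}$ on $\mathcal K$, and $\rho_-,\rho$ for the marginals of $\Omega$.

Identify $\mathcal A_{>0}$ with $M_d\otimes\mathcal A_{>0}$ by the shift. Translation invariance gives a unitary $V:\mathcal K\to\mathcal H\otimes\mathcal K$, unique up to a phase, with $V\pi(b\otimes a)=(b\otimes\pi(a))V$. Put
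$$T(\xi)=\operatorname{Tr}_{\mathcal H}V\xi V^*,\qquad \Pi(\xi)=\rho\operatorname{Tr}\xi .$$
Then $T\rho=\rho$ and
$$\|(\mathrm{id}\otimes(T^n-\Pi))(\Omega\Omega^*)\|_1=\beta_\omega(n).\tag{2}$$

Fix a continuous $\chi:[0,\infty)\to[0,1]$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

**Lemma 2.1.** The $d^l$ largest eigenvalues of $\rho$, and of $\rho_-$, sum to at least $1-\beta(l)/2$. If $\sigma$ is $\rho$ or the marginal of a finite interval, then $\operatorname{Tr}\sigma(1-\chi(e^s\sigma))$ is bounded by a fast function of $s$ that depends only on $\beta$ and $d$.

*Proof.* By (2), $\rho_-\otimes\rho$ is within $\beta(l)$ of a state of rank at most $d^l$. Its $d^l$ largest eigenvalues involve at most $d^l$ eigenvalues of each factor. This gives the first claim.

An interval marginal has the same nonzero spectrum as the marginal on the complement, which has weight at least $1-\beta(l)$ on a subspace of dimension $d^{2l}$. So in both cases the trace is at most $\beta(l)+2d^{2l}e^{-s}$. Take $l=\lfloor s/(4\log d)\rfloor$. ∎

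The next lemma is the Uhlmann cutting argument used in [KSY].

**Lemma 2.2.** For each $m$ there is a unitary $U\in\mathcal A_{(-m,m]}$ with the following property. If $z-y\ge2m$, then $\theta^y(U)\theta^z(U)\Omega$ is within $\sqrt{6\beta(m)}$ of a product vector for the regions $(-\infty,y]$, $(y,z]$, $(z,\infty)$.

*Proof.* Truncate $\rho_-$ and $\rho$ to rank $d^m$ and normalize. Purify them using the sites $(-m,0]$ and $(0,m]$ respectively. Outside $(-m,m]$, the resulting vector $\psi_-\otimes\psi_+$ has a marginal within $3\beta(m)$ of that of $\Omega$. Uhlmann's theorem gives $U$ with $\|U\Omega-\psi_-\otimes\psi_+\|^2\le3\beta(m)$.

Hence projecting $\theta^y(U)\theta^z(U)\Omega$ onto the translate of $\psi_-$ on $(-\infty,y]$ removes squared norm at most $3\beta(m)$. The same holds for $\psi_+$ on $(z,\infty)$. Applying both projections gives a product vector. ∎

The unitaries $\theta^{2mj}(U)$ have disjoint supports. Conjugating the block algebras $\mathcal A_{(2mj,2m(j+1)]}$ by the inverse of their product gives a factorization
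$$\mathcal A=\bigotimes_j\mathcal M_j,\qquad \mathcal M_j=\theta^{2mj}(\mathcal M_0),\qquad\mathcal M_0\subset\mathcal A_{(-m,3m]}.$$
The $j$-th block algebra lies in $\mathcal M_{j-1}\otimes\mathcal M_j\otimes\mathcal M_{j+1}$. By Lemma 2.2 there is a minimal projection $p\in\mathcal M_0$ such that $q=1-p$ satisfies
$$\omega(q)\le6\beta(m).$$
We call these data a *frame of scale $m$*.

## 3. A local certificate

**Proposition 3.1.** There is an absolute constant $\kappa>0$ with the following property. Fix a frame of scale $m$. Let $k$ be $f$-localized with $f$ fast, and suppose
$$\|k-q\|\le\kappa,\qquad \operatorname{dist}(k,\mathcal A_{[-mn,mn]})\le\kappa n^{-3}\quad(n\ge7).\tag{3}$$
Then at most one state $\varphi$ satisfies $\varphi(\theta^x(k^*k))=0$ for all $x$. If it exists, it is tame with a bound depending only on $m$ and $f$, and $k^*k$ is good for it with gap $1/4$.

*Proof.* We use a quantum version of Dobrushin's method; compare [MZe].

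**Step 1: projections.** Put $P_j=\theta^{2mj}(1_{[0,1/2]}(k^*k))$ and $p_j=\theta^{2mj}(p)$. Let $\mathcal M_{j,n}$ be generated by the $\mathcal M_i$ with $|i-j|\ge n$. The algebra $\mathcal M_{0,n}$ commutes with $q$ if $n\ge1$, and with $\mathcal A_{[-mn,mn]}$ if $n\ge7$. So the Riesz formula gives
$$\|P_j-p_j\|\le t(0),\qquad\|[P_j,b]\|\le t(n)\|b\|\quad(b\in\mathcal M_{j,n},\ n\ge1).\tag{4}$$
Here $t(n)=C\kappa$ for $n<7$ and $t(n)=C\min(\kappa n^{-3},f(n))$ for $n\ge7$, with $C$ absolute. Define the convolution kernel
$$\Gamma(i,l)=\sum_j8\,t(\max(|i-j|,|l-j|)).$$
Choose $\kappa$ so small that $\Gamma$ has norm at most $1/2$ on $\ell^1(\mathbb Z)$.

**Step 2: contraction.** Let $E_j:\mathcal A\to\mathcal M_{j,1}$ be defined by $p_jap_j=E_j(a)p_j$. For a projection $P$ put
$$\Phi^P(a)=PaP+(1-P)E_j(a)(1-P),\qquad\Phi_j=\Phi^{P_j}.$$
These maps are unital and completely positive. We have $\Phi^{p_j}=E_j$ and $\|\Phi^P-\Phi^{P'}\|\le4\|P-P'\|$. For $b\in\mathcal M_{j,1}$ we have $\|\Phi^P(b)-b\|=\|[P,b]\|$.

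Let $v_i(a)=\sup\|[a,u]\|$ over unitaries $u\in\mathcal M_i$. Averaging over these unitary groups in order of distance from $j$ gives
$$a=\operatorname{tr}(a)+\sum_{n\ge0}a_n,\qquad a_n\in\mathcal M_{j,n},\qquad\|a_n\|\le\sum_{|l-j|=n}v_l(a).\tag{5}$$
We claim that
$$v_i(\Phi_ja)\le1_{i\ne j}\,v_i(a)+\sum_l8\,t(\max(|i-j|,|l-j|))\,v_l(a).\tag{6}$$

For $i=j$, use $v_j(\Phi_ja)\le2\|(\Phi_j-E_j)a\|$ together with (4) and (5).

For $i\ne j$, let $u\in\mathcal M_i$ be unitary and put $P'=uP_ju^*$. Then $u\Phi_j(a)u^*=\Phi^{P'}(uau^*)$, so
$$\|[\Phi_ja,u]\|\le v_i(a)+\|(\Phi^{P'}-\Phi_j)a\|.$$
The projection $P'$ obeys the commutator bounds in (4), and $\|P'-P_j\|\le t(|i-j|)$. Hence $\|(\Phi^{P'}-\Phi_j)a_n\|\le4t(\max(|i-j|,n))\|a_n\|$. This proves (6).

For finite $\Lambda$ put $\mathcal L_\Lambda=\sum_{j\in\Lambda}(\Phi_j-\mathrm{id})$ and $a(s)=e^{s\mathcal L_\Lambda}a$. Expanding in powers of $\sum_{j\in\Lambda}\Phi_j$ and using (6) gives, componentwise,
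$$v(a(s))\le e^{s(\Gamma-1_\Lambda)}v(a).$$
For local $a$, the right side tends to $e^{s(\Gamma-1)}v(a)$ in $\ell^1$ as $\Lambda\uparrow\mathbb Z$, locally uniformly in $s$. By (5),
$$\limsup_\Lambda\|a(s)-\operatorname{tr}a(s)\|\le C_ae^{-s/2}.\tag{7}$$

**Step 3: uniqueness and gap.** A state $\varphi$ as in the statement has $\varphi(P_j)=1$, so $\varphi\circ\Phi_j=\varphi$. By (7) it is unique. It is therefore translation invariant. It is pure because such states form a face.

In its GNS representation $\Phi_j(a)\Omega=P_ja\Omega$. Thus $a(s)\Omega=e^{-sH_\Lambda}a\Omega$ with $H_\Lambda=\sum_{j\in\Lambda}(1-P_j)$. Let $a$ be local with $\varphi(a)=0$ and $\|a\Omega\|=1$, and put $\mathcal E=\sum_j\|(1-P_j)a\Omega\|^2$. Jensen's inequality and (7) give $e^{-s\mathcal E}\le2C_ae^{-s/2}$ for all $s$. So $\mathcal E\ge1/2$.

Since $k^*k\ge(1-P_0)/2$, inequality (1) holds for $h=k^*k$ with $\gamma=1/4$. By uniqueness, $\varphi$ is the only translation-invariant minimizer.

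**Step 4: clustering.** Let $\varphi'$ be the product of the restrictions of $\varphi$ to $\bigotimes_{j<0}\mathcal M_j$ and $\bigotimes_{j\ge0}\mathcal M_j$. By (4), $\varphi'(1-P_j)\le2t(|j|)$ for $j\ne0$. Also, for every $b$,
$$|\varphi'(\Phi_jb-b)|\le3\|b\|\,\varphi'(1-P_j)^{1/2}.$$
Apply to each $a_n$ in (5) the better of this bound and (4), and sum over $j$. This gives $|\varphi'(\mathcal L_\Lambda a)|\le\sum_lw(|l|)v_l(a)$ with $w$ fast. Integrating $\frac d{ds}\varphi'(a(s))$ and using Step 2, we get
$$|\varphi'(a)-\varphi(a)|\le\sum_lw(|l|)\big((1-\Gamma)^{-1}v(a)\big)_l .$$
The kernel of $(1-\Gamma)^{-1}$ has a fast bound, because
$$\Gamma^N(0,l)\le\min\Big(2^{-N},\ N\sup_{|i|\ge|l|/N}\Gamma(0,i)\Big).$$
So the norm of $\varphi'-\varphi$ on $\mathcal M_{0,n}$ is fast in $n$. This norm bounds $\beta_\varphi(4m(n+1))$. ∎

## 4. Parent Hamiltonians

**Proposition 4.1.** For an equivariant tame family $\omega_x$, there are a fast $f$ and an equivariant norm-continuous family of $f$-localized interactions $h_x$ with $h_x$ good for $\omega_x$.

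*Proof.* Take $\beta(n)=Ce^{-n^\alpha}$. For a state $\omega$ of the family, let $\sigma$ be its marginal on $I=(-2n,2n]$. Put $\lambda=e^{-n^\alpha/2}$ and $R_n=\chi(\sigma/\lambda)$. This depends continuously on $\omega$.

Let $b\in\mathcal A_{(-n,n]}$. By the Schmidt decomposition,
$$\|\sigma^{1/2}(b-\omega(b))\sigma^{1/2}\|_1=\sup_{b'\in\mathcal A_{I^c},\,\|b'\|\le1}|\omega(bb')-\omega(b)\omega(b')|\le3\beta(n)\|b\|.$$
Hence $\|R_n(b-\omega(b))R_n\|\le3\beta(n)\|b\|/\lambda$. Taking $b=a^*a$ and using Lemma 2.1, we find a fast $f_1$ with
$$\|(1-R_n)\Omega\|\le f_1(n),\qquad\|aR_n\|\le\|a\Omega\|+f_1(n)\|a\|\quad(a\in\mathcal A_{(-n,n]}).$$

Fix $x_0$ and a frame of large scale $m$ for $\omega_{x_0}$. Put
$$n_i=3m2^i,\qquad k_0=q,\qquad k_{i+1}=k_i(1-R_{n_i}).$$
Then $k_i$ is a contraction in $\mathcal A_{(-n_i,n_i]}$, and
$$\|k_{i+1}\Omega\|\le f_1(n_i),\qquad\|k_{i+1}-k_i\|\le\|k_i\Omega\|+f_1(n_i).$$
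So $k_i$ converges, uniformly in $\omega$, to an element $k$ with $k\Omega=0$ and
$$\|k-q\|\le\omega(q)^{1/2}+2\sum_{j\ge0}f_1(n_j),\qquad\|k-k_i\|\le2\sum_{j\ge i-1}f_1(n_j)\quad(i\ge1).$$
For $m$ large and $x$ near $x_0$, condition (3) holds. By Proposition 3.1, $k^*k$ is good for $\omega_x$ with gap $1/4$. Glue finitely many such local families with a partition of unity, then average over $G$. Both operations preserve goodness. ∎

## 5. Stability

**Theorem 5.1.** Let $h$ be $f$-localized and good for $\omega$. There are $\epsilon_0,\gamma'>0$ and a fast $\beta'$ such that every $f$-localized interaction $h'$ with $\|h'-h\|<\epsilon_0$ has exactly one ground state. This state has gap $\gamma'$ and is tame with bound $\beta'$.

This implies Theorem B. The plan is to build an element $k$ satisfying (3) out of operators that strictly lower the energy.

Normalize $\omega(h)=0$ and write $h_x=\theta^x(h)$. A *move* is a finite column $S=(s_\alpha)$ over $\mathcal A_{[-6m,6m]}$ with $S^*S=1$. Its energy cost is
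$$D(S)=S^*[H,S]=\sum_x(S^*h_xS-h_x).$$
The costs form a convex set, and $\|[H,S]\|\le Cm$.

**Lemma 5.2.** Fix $\eta>0$. For all large $m$, every state $\varphi$ with $\varphi(D(S))\ge-\eta$ for all moves satisfies
$$\|(\varphi-\omega)|_{[-3m,3m]}\|\le2\sqrt{2\eta/\gamma}.$$

*Proof.* Replacing the state on an interval $J\subset[-6m,6m]$ by $\omega|_J$ is a move. Its expected cost is $-\sum_{x\in J}\varphi(h_x)+O(1)$. So $\sum_{x\in J}\varphi(h_x)\le C+\eta$.

Take $J=[-5m,-4m]$ or $J=[4m,5m]$. As $m\to\infty$, every limit point of $|J|^{-1}\sum_{x\in J}\varphi\circ\theta^x$ is translation invariant and has energy at most $0$. Hence these averages tend to $\omega$, uniformly over the states $\varphi$ in question.

Now take a second copy of the chain. Put $\hat H=H\otimes1+1\otimes H$ and $\hat\omega=\omega\otimes\omega$. Let $U$ be the unitary of Lemma 2.2 at a scale $l$. Let $\hat U$ apply $\theta^y(U)\theta^z(U)$ to both copies, let $F$ exchange the copies on $(y,z]$, and put $\Sigma=\hat U^*F\hat U$. By Lemma 2.2,
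$$\|(\Sigma-1)(\Omega\otimes\Omega)\|\le C\sqrt{\beta(l)}.$$

Conjugation by $\Sigma$ is trivial outside $(y-l,z+l]$ and is the exchange on $(y+l,z-l]$. The terms of $\hat H$ are exchange invariant. Therefore $\|[\hat H,\Sigma]\|\le Cl$, and
$$\Sigma^*[\hat H,\Sigma]=\theta^y(c_-)+\theta^z(c_+)+o(1)\qquad(z-y\to\infty),$$
where $c_\pm\in\mathcal A\otimes\mathcal A$ do not depend on $y,z$. Since $\hat\omega([\hat H,\Sigma])=0$,
$$\hat\omega(\Sigma^*[\hat H,\Sigma])=\hat\omega((\Sigma-1)^*[\hat H,\Sigma])\le Cl\sqrt{\beta(l)}.$$
Fix $l$ so that this is less than $\eta/2$. By averaging over positions, for large $m$ there are $y\in[-5m,-4m]$ and $z\in[4m,5m]$ with
$$(\varphi\otimes\omega)(\Sigma^*[\hat H,\Sigma])\le\eta.$$

The left side equals $\varphi(D(S))+\omega(D(S'))$, where $S$ and $S'$ are the moves that $\Sigma$ induces on the two copies. So $\omega(D(S'))\le2\eta$. By (1), $\sum_\alpha|\omega(s'_\alpha)|^2\ge1-2\eta/\gamma$. Thus the new state of the second copy is within $2\sqrt{2\eta/\gamma}$ of $\omega$. That state equals $\varphi$ on $[-3m,3m]$. ∎

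*Proof of Theorem 5.1.* Put $\epsilon=\kappa^2/32$ and choose $\eta$ with $2\sqrt{2\eta/\gamma}\le\epsilon/2$. Take a frame of large scale $m$ for $\omega$. Constants below do not depend on $m$.

By Lemma 5.2, each state $\varphi$ either has $\varphi(q)\le\epsilon$ or admits a move with $\varphi(D(S))<-\eta$. In both cases $\inf_S\varphi(q+D(S)/\eta)\le\epsilon$. The minimax theorem gives a single move $S$ with
$$q\le2\epsilon-D(S)/\eta.\tag{8}$$

Write $g*a=\int g(t)\tau_t(a)\,dt$ and $\hat g(\nu)=\int g(t)e^{i\nu t}dt$. If $\hat g$ vanishes on $(-\gamma',\infty)$, call $g*a$ *lowering*. In the GNS representation of any ground state, a lowering operator annihilates the spectral subspace $[0,\gamma')$ of the Hamiltonian. Such filters are used for cooling in [DCL, CHPZ].

Our kernels $w,u,g$ below have compactly supported Fourier transforms of Gevrey class. So they and their derivatives have fast bounds.

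**Step 1: the time average of $q$.** Put $\Delta=\eta\epsilon$. Choose a real $w$ with $\|w\|_2=1$ and $\operatorname{supp}\hat w\subset[-\Delta,\Delta]$. Put $S_\nu=(e^{-i\nu t}w)*S$. Plancherel's theorem for $t\mapsto w(t)\tau_t(S)$ gives, weakly in every representation,
$$\int S_\nu^*S_\nu\frac{d\nu}{2\pi}=1,\qquad\int\nu\,S_\nu^*S_\nu\frac{d\nu}{2\pi}=w^2*D(S),\qquad\int\nu^2S_\nu^*S_\nu\frac{d\nu}{2\pi}\le Cm^2.$$
Hence
$$-w^2*D(S)\le2\Delta+\frac Cm+b_1,\qquad b_1=\int_{-m^3}^{-2\Delta}|\nu|\,S_\nu^*S_\nu\frac{d\nu}{2\pi}.$$
By (8), $w^2*q\le5\epsilon+b_1/\eta$ for large $m$.

**Step 2: removing the average.** Put $y=q-w^2*q$. Choose a real even $u$ with $\hat u=1$ on $[-1,1]$, and write $u_\lambda(t)=\lambda u(\lambda t)$. Then
$$\|u_\lambda*y\|\le C\lambda,\qquad\|y-u_\lambda*y\|\le Cm/\lambda .$$
Fix $\gamma'\le\Delta$ so that the first bound is at most $\epsilon$ at $\lambda=\gamma'$. Choose $N=O(\log m)$ so that the second is at most $\epsilon$ at $\lambda=2^N\gamma'$.

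Write $u_2-u=g+\bar g$ with $\hat g$ supported in $(-\infty,-1]$, and put $Z=\sum_{i=0}^{N-1}g_{2^i\gamma'}*y$. Telescoping gives
$$y\le2\epsilon+Z+Z^*\le3\epsilon+Z^*Z/\epsilon.$$
Therefore
$$q\le8\epsilon+b,\qquad b=b_1/\eta+Z^*Z/\epsilon.\tag{9}$$

**Step 3: perturbation.** Keep $S$ and $y$ fixed. Define $b'$ as we defined $b$, but using the dynamics of $h'$ in $S_\nu$ and $Z$. Put
$$k=q\,b'(b'+8\epsilon)^{-1}.$$
For $h'=h$, inequality (9) gives
$$\|q-k\|^2=(8\epsilon)^2\|(b+8\epsilon)^{-1}q(b+8\epsilon)^{-1}\|\le8\epsilon=\kappa^2/4.$$
By (F1), $\operatorname{dist}(b',\mathcal A_{[-6m-n,6m+n]})\le m^Cf_2(n)$, with $f_2$ fast and independent of $m$ and $h'$. The resolvent identity gives a bound of the same form for $k$. Fix $m$ so large that the second condition in (3) holds for all $h'$. By continuity, the first condition holds for $h'$ near $h$.

The operator $b'$ and its translates are positive combinations of terms $a^*a$ with $a$ lowering for $h'$. So in the GNS representation of any ground state of $h'$, every $\theta^x(k)$ annihilates the spectral subspace $[0,\gamma')$.

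Ground states always exist. By Proposition 3.1 the ground state is unique and uniformly tame, and every unit vector of this subspace induces it. By irreducibility the subspace is one-dimensional, which is the gap. ∎

Equivariant homotopies of tame families will mean equivariant tame families over $X\times[0,1]$.

**Proposition 5.3.** Passing to ground states is a bijection from $[X,\mathcal G]^G$ to the set of homotopy classes of equivariant tame families over $X$.

*Proof.* Take a compact set of $f$-localized good interactions. By Theorem 5.1, it has a neighbourhood, among $f$-localized interactions, on which ground states are unique, gapped and uniformly tame. They are weak\*-continuous there, because limits of ground states are ground states. So the map is well defined.

Let $E_R$ be the tracial conditional expectation onto $\mathcal A_{[-R,R]}$. It is equivariant, preserves $f$-localization, and tends to the identity uniformly on $f$-localized elements.

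For surjectivity, take $h_x$ from Proposition 4.1. For large $R$, the family $E_Rh_x$ lies in $\mathcal G$. The segments from $h_x$ to $E_Rh_x$ give a tame homotopy of ground states.

For injectivity, suppose the ground states of two families in $\mathcal G$ are homotopic. Apply Proposition 4.1 to this homotopy. Join its ends linearly to the two given families. All interactions obtained are good, by convexity. For large $R$, applying $E_R$ gives a homotopy in $\mathcal G$ with the given ends. ∎

## 6. The invariants

Let $\omega_x$ be an equivariant tame family over a finite $G$-CW complex $X$. We make the algebras of compact operators $\mathfrak K_x=\mathbb K(\mathcal K_x)$ into a bundle. For $X$ a point, the construction is Ogata's index [O2]. For a related construction without symmetry, see [Sp].

**Lemma 6.1.** For $a_1,\dots,a_k\in\mathcal A_{[1,l]}$, the function $\operatorname{Tr}(\rho_x\pi_x(a_1)\cdots\rho_x\pi_x(a_k))$ is continuous.

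*Proof.* Let $\sigma$ be the marginal on $[1,n]$. Let $C_Y$ be the appropriate cyclic permutation of $k$ copies of the region $Y$, and put $a=a_1\otimes\dots\otimes a_k$. The global permutation fixes $\Omega^{\otimes k}$. Taking expectations in this vector,
$$\operatorname{Tr}(\sigma a_1\cdots\sigma a_k)=\langle C_{[1,n]}\,a\rangle=\langle C_{\le0}^{-1}\,a\,C_{>n}^{-1}\rangle .$$
Up to an error $k\beta(n-l)\|a\|$, the last expression factorizes as
$$\operatorname{Tr}(\rho\pi(a_1)\cdots\rho\pi(a_k))\operatorname{Tr}\rho^k.$$
This product is thus a uniform limit of continuous functions. Taking all $a_i=1$ shows that $\operatorname{Tr}\rho^k>0$ is continuous. ∎

Finite sums of sections $\pi(a_0)\rho\pi(a_1)\cdots\rho\pi(a_k)$, $k\ge1$, form a \*-algebra that is dense in each fibre and has continuous traces. By polynomial approximation, $\operatorname{Tr}g(s^*s)$ is continuous for each such section $s$ and each continuous $g$ vanishing near $0$. So norms are continuous, and rank-one projections exist locally. By [Dix, Theorem 10.8.8], these sections define a locally trivial bundle $\mathfrak K(\omega)$. The group $G$ acts continuously on it, as one sees on the generating sections.

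$G$-bundles of compact operators are classified up to equivariant Morita equivalence by their class in $H^3_G(X;\mathbb Z)$. Equivariant line bundles are classified by $H^2_G(X;\mathbb Z)$. For both facts see [AS, §6] and [Tu]. Define $\delta(\omega)=[\mathfrak K(\omega)]$.

In a local trivialization, $\rho_x$ is trace-norm continuous and $\pi_x$ is strongly continuous. We use the following observation twice.

**(P)** *Let $Y_x$ be a relatively compact family of Hilbert–Schmidt operators into the space of a strongly continuous family of irreducible representations $\pi_x$. If $Y_x^*\pi_x(a)Y_x$ is weakly continuous for each $a$, then $Y_x$ is continuous modulo phases.*

Indeed, a limit point $Y$ at $x$ satisfies $Y^*\pi_x(a)Y=Y_x^*\pi_x(a)Y_x$ for all $a$. By irreducibility, $Y$ is a phase times $Y_x$.

Apply (P) to $Y_x=V_x\rho_x^{1/2}$ and $\mathrm{id}\otimes\pi_x$. Relative compactness holds because $Y^*Y=\rho=\operatorname{Tr}_{\mathcal H}YY^*$. So locally we can choose phases making $V_x\rho_x^{1/2}$ continuous. By the intertwining property, the unitaries $V_x$ are then strongly continuous. The lines $\mathbb CV_x$ form an equivariant line bundle $L(\omega)$. Define $c(\omega)=c_1^G(L(\omega))$.

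Both classes commute with pullback, so they are homotopy invariants.

## 7. Deformation to matrix product states

A *tensor* on a Hilbert space $\mathcal W$ is a compact operator $A=(A_i):\mathcal W\to\mathcal H\otimes\mathcal W$. Write $A^{(n)}:\mathcal W\to\mathcal H^{\otimes n}\otimes\mathcal W$ for its iterates, and $T_A(\xi)=\sum_iA_i\xi A_i^*$. Maps on the trace class carry the diamond (completely bounded) norm.

Call $A$ *regular* if, for some $r>0$, the maps $r^{-n}T_A^n$ converge to a rank-one map
$$\Pi_A=\sigma\operatorname{Tr}(e\,\cdot),\qquad\sigma,e\ge0,\quad\operatorname{Tr}e\sigma=1.$$
In finite dimensions this says that $T_A$ has a simple, strictly dominant, positive eigenvalue. By spectral perturbation theory, regularity is an open condition, $r$ and $\Pi_A$ are continuous, and the convergence is locally uniformly exponential.

A regular tensor defines a translation-invariant state, unchanged by rescaling $A$:
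$$\omega_A(a)=\operatorname{Tr}\sigma\mathbb E(a),\qquad\mathbb E(a)=r^{-n}A^{(n)*}(a\otimes e)A^{(n)}\quad(a\in\mathcal A_{[1,n]}).$$
If $\Xi$ is a purification of $\sigma$, then
$$\beta_{\omega_A}(n)\le\|e\|\,\|(\mathrm{id}\otimes(r^{-n}T_A^n-\Pi_A))(\Xi)\|_1.\tag{10}$$
To see this, note that the left block is described by $r^{-l}A^{(l)}\sigma A^{(l)*}$. This extends $\sigma$, so it arises from $\Xi$ by a channel on the purifying system. The right block is produced by a completely positive map of norm $\|e\|$. Inserting $\Pi_A$ between the two gives the product of the marginals.

For a $G$-line bundle $L$ and a $G$-bundle of compact operators $\mathfrak K$, let $\mathcal R(L,\mathfrak K)\subset L^*\otimes\mathcal H\otimes\mathfrak K$ be the open set of regular tensors.

**Lemma 7.1.** Let $A$ be an equivariant section of $\mathcal R(L,\mathfrak K)$ that has finite rank at each point. Then $\omega_A$ is a tame family with invariants $(c_1^G(L),[\mathfrak K])$.

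*Proof.* Work first at one point, and scale so that $r=1$. The space $\mathcal W_1=\operatorname{ran}\sigma$ is finite-dimensional, and $\sum_iA_i\mathcal W_1=\mathcal W_1$. Let $J^*\pi(\cdot)J$ be the minimal Stinespring dilation of the compression of $\mathbb E$ to $\mathcal W_1$. The formula
$$V\pi(a)J=(\mathrm{id}\otimes\pi)(a)(1\otimes J)A$$
defines an intertwining isometry. It is onto because $\sum_iA_i\mathcal W_1=\mathcal W_1$.

We show that $\pi$ is irreducible. If $N$ commutes with $\pi$, then $V^{(n)}NV^{(n)*}=1\otimes N_n$ with $\|N_n\|=\|N\|$. For $a\in\mathcal A_{[1,l]}$ and $n\ge l$, on $\mathcal W_1$ we have
$$J^*\pi(a)NJ=A^{(l)*}\big(a\otimes (T_A^*)^{n-l}(J^*N_nJ)\big)A^{(l)}.$$
Along a subsequence, the right side tends to $\nu J^*\pi(a)J$, with a scalar $\nu$ independent of $a$. By minimality $N=\nu$.

The restriction of $V$ to $J\mathcal W_1$ is a finite-dimensional isometric tensor that generates $\omega_A$, and the powers of its transfer operator converge to a rank-one map. So $\omega_A$ is pure [FNW]. By (10) the family is tame. Its half-chain data are $\pi$, $V$ and $\rho=J\sigma J^*$.

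Put $Y=J\sigma^{1/2}$. Then $YY^*=\rho$, and
$$Y^*\pi(a)Y=\sigma^{1/2}\mathbb E(a)\sigma^{1/2},\qquad Y^*\pi(a)V_iY=\sigma^{1/2}\mathbb E(a)A_i\sigma^{1/2}.$$
By (P) and the first identity, the line $\mathbb CY$ is continuous. It gives an invariant rank-one projection in $\mathfrak K(\omega_A)\otimes\mathfrak K^{\rm op}$, so the two bundles have the same class. The second expression is continuous, and is nonzero for some $a$ and $i$. So $A\mapsto V$ is a continuous equivariant isomorphism $L\to L(\omega_A)$. ∎

**Proposition 7.2.** Let $\omega_x$ be an equivariant tame family over $X$. Put $F_s=\chi(e^s\rho)$ and $A_s=(1\otimes F_s)V$. For $s\geq s_0$, this is an equivariant finite-rank section of $\mathcal R(L(\omega),\mathfrak K(\omega))$. The states $\omega_{A_s}$, completed by $\omega$ at $s=\infty$, form a tame family over $X\times[s_0,\infty]$.

*Proof.* The tensors are norm-continuous in $(x,s)$. All estimates below are uniform in $x$, and $o(1)$ refers to $s\to\infty$. Write $A=A_s$.

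By Lemma 2.1, $\|(1\otimes(1-F_s))\Omega\|\le\epsilon$ for a fast function $\epsilon=\epsilon(s)$. Also $(1-F_s)^2\le1-F_s^2$. Telescoping in the two possible orders gives
$$\|(A^{(k)}-V^{(k)})\Omega\|\le k\epsilon,\qquad\|(A^{(k)}-V^{(k)})\xi\|^2\le k\big(\|\xi\|^2-\|A^{(k)}\xi\|^2\big).\tag{11}$$
Here $\xi$ is any vector in $\mathcal K$ tensored with a reference system.

Choose $n=\lceil s^b\rceil$, with $b$ so large that $e^s\beta(n)\to0$. Put $N=n^3+1$ and $B=T_A^N$.

**Step 1: $\|(1-\Pi)B\|=o(1)$.** Let $\xi$ be a unit vector. Split the steps $2,\dots,N$ into $n^2$ windows of length $n$. In some window, $\|A^{(k)}\xi\|^2$ drops by at most $n^{-2}$. By (11), we may replace $A$ by $V$ in that window at a cost $n^{-1/2}$.

The vector entering the window has its $\mathcal K$-component in the spectral subspace $\{\rho\ge e^{-s}\}$. So it equals $(Y\otimes1)\Omega$ with $\|Y\|^2\le e^s$. By (2), the state leaving the window is within $2n^{-1/2}+e^s\beta(n)$ of $\zeta\otimes\rho$, for some $\zeta\ge0$ of trace at most one.

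The remaining steps change $\rho$ by at most $2N\epsilon$, by (11). Since $(1-\Pi)\rho=0$, the claim follows.

**Step 2: regularity.** We have $\|B\|\le1$ and $\|B\rho-\rho\|_1\le2N\epsilon$. By Step 1, $B$ is within $o(1)$ of the rank-one idempotent $\Pi+\Pi B(1-\Pi)$, whose norm is at most $3$. So $B$ has a rank-one Riesz projection $\Pi_A$, with a real eigenvalue $\mu=1+o(1)$, and $\|B-\Pi_A\|=o(1)$.

The projection $\Pi_A=\lim_j\mu^{-j}B^j$ is positive and commutes with $T_A$. Hence $A$ is regular with $r=\mu^{1/N}$, and
$$\|r^{-k}T_A^k-\Pi_A\|\le C2^{-k/N}.\tag{12}$$
Normalize $\sigma=\Pi_A\rho$, so that $\operatorname{Tr}e\rho=1$. Applying $1-\Pi_A$ and $\Pi_A$ to $B\rho-\rho$ gives
$$\|\sigma-\rho\|_1+|\mu-1|\le CN\epsilon.\tag{13}$$
Since $\|\Pi_A\|\le1+o(1)$, we also have $\|e\|\le1+o(1)$.

**Step 3: uniform clustering.** For $k\ge N^2$, (10) and (12) give $\beta_{\omega_A}(k)\le C2^{-\sqrt k}$.

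For $k\le N^2$, write $r^{-k}T_A^k-\Pi_A=(1-\Pi_A)r^{-k}T_A^k$. By (13) and the Powers–Størmer inequality, we can choose $\Xi$ within $C\sqrt{N\epsilon}$ of $\Omega\Omega^*$. Then (2), (10), (11) and (13) give
$$\beta_{\omega_A}(k)\le C\big(\beta(k)+N^2\epsilon+\sqrt{N\epsilon}\big).$$
Here $k$ is at most a fixed power of $s$, and $\epsilon$ is fast in $s$. So the right side has a fast bound in $k$ that is independent of $s$.

**Step 4: continuity at $s=\infty$.** Let $a\in\mathcal A_{[1,k]}$ with $0\le a\le1$. Put $\rho_a=\operatorname{Tr}_{\mathcal H^{\otimes k}}(aV^{(k)}\rho V^{(k)*})$, so that $0\le\rho_a\le\rho$. By (11) and (13), $\omega_A(a)=\operatorname{Tr}e\rho_a+o(1)$.

The positive operator $\|e\|-e$ has expectation $o(1)$ in $\rho$, and hence in $\rho_a$. So $\omega_A(a)\to\operatorname{Tr}\rho_a=\omega(a)$. ∎

## 8. The space of regular tensors is weakly contractible

**Proposition 8.1.** Let $\mathcal H$ be an ample representation of a compact group $K$. Let $K$ act projectively on $\mathcal W$, so that each irreducible representation with the same multiplier occurs infinitely often. Then the space of $K$-equivariant regular tensors on $\mathcal W$ is nonempty and weakly contractible.

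*Proof.* Regularity is open. So any compact family is homotopic to its compression to a finite-dimensional invariant subspace $W_0$. Let $D=\dim W_0\ge1$.

For a large $n$, embed $W=\bigoplus_{k=0}^{n-1}\mathcal H^{\otimes k}\otimes W_0$ equivariantly in $\mathcal W$, extending the inclusion of $W_0$. Call $k$ the degree. Let $P=P_1+\dots+P_n$, with equivariant maps $P_k:W_0\to\mathcal H^{\otimes k}\otimes W_0$. Define a tensor
$$M_P:W\to\mathcal H\otimes W=\bigoplus_{k=1}^n\mathcal H^{\otimes k}\otimes W_0$$
to be $P$ on $W_0$ and the identity on the other summands.

We will find $n$ and $Q=Q_2+\dots+Q_n$ such that
$$M_{A+tQ}\text{ is regular for every tensor }A\text{ on }W_0\text{ and every }t\neq0.\tag{14}$$
This suffices. The segment from a regular $A$ to $M_A$ is block triangular, with diagonal blocks $A$ and a nilpotent tensor, so it stays regular. Then $M_{(1-t)A+tQ}$ contracts the family to $M_Q$.

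**Step 1: invariant subspaces force a factorization of $P_n$.** Let $U\subset W$ satisfy $M_PU\subset\mathcal H\otimes U$. Let $U_0$ be its projection to $W_0$, let $U^+\subset U$ be the kernel of this projection, and put $U'=U\cap W_0$.

Let $\operatorname{gr}_kU$ be the space of degree-$k$ components of vectors in $U$ of degree at most $k$. Choose complements $\operatorname{gr}_kU=\operatorname{gr}_kU^+\oplus Z_k$. Then $Z_0=U'$ and $\sum_k\dim Z_k=\dim U_0$.

Invariance gives $\operatorname{gr}_kU^+\subset\mathcal H\otimes\operatorname{gr}_{k-1}U$ and $P_nU_0\subset\mathcal H\otimes\operatorname{gr}_{n-1}U$. Hence
$$P_nU_0\subset\sum_{k=0}^{n-1}\mathcal H^{\otimes(n-k)}\otimes Z_k.$$
So the image $\bar P_n$ of $P_n$ in $U_0^*\otimes\mathcal H^{\otimes n}\otimes(W_0/U')$ is a sum of at most $\dim U_0-\dim U'$ terms, each of which is a product across a cut between two of the $n$ sites. The number of terms is at most
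$$j=\min(\dim U_0,\ \dim W_0/U')\le D.$$

**Step 2: a top term with no such factorization.** Put $E=W_0^*\otimes\mathcal H\otimes\mathcal H\otimes W_0$. By ampleness, for all large $l$ we have $\mathcal H^{\otimes l}\supset\mathbb C\phi\oplus E^*$, with $\phi\neq0$ invariant. Let $I\in E\otimes\mathcal H^{\otimes l}$ represent the inclusion of $E^*$.

Take $n=2+(D+1)l$. Divide the sites into the first site, $D+1$ segments of length $l$, and the last site. Assign the two factors $\mathcal H$ of $E$ to the first and last sites. Put
$$Q_n=\sum_{i=1}^{D+1}\phi^{\otimes(i-1)}\otimes I\otimes\phi^{\otimes(D+1-i)}.$$

Suppose $P_n=tQ_n$ with $t\ne0$. Some segment contains none of the cuts of Step 1 in its interior. Contract that segment with a functional $y$ such that $y(\phi)=0$. Contract each other segment with a product of one-site functionals that takes the value $1$ on $\phi$.

This turns $P_n$ into $t\,y(I)$, which is an arbitrary element of $E$. So it turns $\bar P_n$ into an arbitrary matrix in
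$$(U_0^*\otimes\mathcal H)\otimes(\mathcal H\otimes W_0/U'),$$
which can have rank $dj$. But each product term becomes a matrix of rank at most one. Thus $dj\le j$, and $j=0$.

So every invariant $U$ has $U_0=0$ or $U\supset W_0$. In the first case $M_P$ is nilpotent on $U$. In the second it is nilpotent on $W/U$. Therefore $M_P$ has at most one nonzero composition factor, whatever $P_1,\dots,P_{n-1}$ are.

**Step 3: aperiodicity.** The nonzero spectrum of $T_{M_P}$, with multiplicities, is that of this factor. By the Perron–Frobenius theorem of [EH], a nonzero irreducible tensor is either regular, or has degree one for a $\mathbb Z/\ell$-grading with $\ell>1$. In the latter case the vector
$$\Psi_N(P)=\operatorname{Tr}_WM_P^{(N)}\in\mathcal H^{\otimes N}$$
vanishes unless $\ell\mid N$. So it is enough to make $\Psi_N\ne0$ for two distinct primes $N$.

The vector $\Psi_N(P)$ is a polynomial in $P_1,\dots,P_{N-1}$, plus the sum of the $N$ cyclic shifts of $\operatorname{Tr}_{W_0}P_N$.

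Let $C_N\subset\mathcal H^{\otimes N}$ be the space of vectors invariant under $K$ and under cyclic shifts. By ampleness and supermultiplicativity, $\dim(\mathcal H^{\otimes N})^K$ grows exponentially. For prime $N$, a nontrivial shift has trace $\int_K\operatorname{Tr}_{\mathcal H}(g^N)\,dg$ on that space, which is at most $d$ in modulus. So $\dim C_N\to\infty$ along primes.

Choose primes $N_1<N_2$ with $\dim C_{N_i}>dD^2+2$, and then $l$ so large that $n>N_2$. By dimension, we can choose:

- $\phi_1\in C_{N_1}$ outside the image of the polynomial map $(z,A)\mapsto z\Psi_{N_1}(A)$, and put $Q_{N_1}=\phi_1\otimes1$;
- $\phi_2\in C_{N_2}$ outside the image of $(z,t,A)\mapsto z\Psi_{N_2}(A+tQ_{N_1})$, and put $Q_{N_2}=\phi_2\otimes1$.

Let $Q=Q_{N_1}+Q_{N_2}+Q_n$. For $t\ne0$, the term $tN_iD\phi_i$ in $\Psi_{N_i}(A+tQ)$ cannot be cancelled. This proves (14). ∎

## 9. Proofs of Theorem A and the corollaries

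*Proof of Theorem A.* By Proposition 5.3, it suffices to classify equivariant tame families. Let $L$ represent an ample class $c$. Call a $G$-bundle $\mathfrak K$ *stabilized* if it has a tensor factor $\mathbb K(L^2(G)\otimes\ell^2)$. Every bundle is an invariant corner of its stabilization, which has the same class.

**Claim.** If $\mathfrak K$ is stabilized, an equivariant section of $\mathcal R(L,\mathfrak K)$ over a $G$-subcomplex extends to the whole complex.

Over a cell $G/K\times D^n$, we must extend a section of the map $\mathcal R^K\to D^n$ of $K$-fixed points. This map is a Serre microfibration. Indeed, a lift can be continued as a constant in a non-equivariant trivialization and then averaged over $K$, and it stays regular for a short time.

Ampleness passes to closed subgroups, and $L^2(G)$ contains every irreducible representation of $K$. So Proposition 8.1, applied to $L_x^*\otimes\mathcal H$, shows that the fibres are nonempty and weakly contractible. A microfibration with such fibres is a Serre fibration [W, Lemma 2.2]. Hence the section extends, proving the claim.

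Any section can be made of finite rank by replacing $A$ with $A\chi(A^*A/\lambda)$. This is continuous in $\lambda$ and tends to $A$ uniformly as $\lambda\to0$, so it is regular for small $\lambda$.

**Existence.** Choose a stabilized $\mathfrak K$ of class $\delta$. The claim gives a section, which we make of finite rank. By Lemma 7.1 it defines a tame family with invariants $(c,\delta)$.

**Uniqueness.** Let $\omega^0,\omega^1$ both have invariants $(c,\delta)$. Identify both line bundles with $L$. The bundles $\mathfrak K(\omega^i)$ are equivariantly Morita equivalent. So both are invariant corners of one stabilized bundle $\mathfrak K$, the stabilization of a linking algebra.

By Proposition 7.2, $\omega^i$ is homotopic to $\omega_{A^i}$ for a finite-rank section $A^i$ of $\mathcal R(L,\mathfrak K)$. The claim, applied to $X\times[0,1]$, joins $A^0$ to $A^1$. Make this homotopy of finite rank, and reconnect its ends to the $A^i$ by letting $\lambda\to0$. Lemma 7.1 turns it into a tame homotopy. ∎

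*Proof of Corollary 1.* For trivial $G$ every class is ample, since $d\ge2$. By Theorem B, $\mathcal G$ is open in $\mathbb R^\infty$, so it has the weak type of a countable CW complex. On this complex, naturality and the Milnor sequence give a map to $K(\mathbb Z,2)\times K(\mathbb Z,3)$ inducing $(c,\delta)$.

This map is bijective on free homotopy classes of maps from spheres. Hence $\mathcal G$ is connected and simply connected, and the map is a weak equivalence. Paths have bounded range and a uniform gap, by compactness and Theorem B. ∎

*Proof of Corollary 2.* Suppose $K$ is finite and no $g\ne1$ acts as a scalar. By the character formula, an irreducible representation $E$ occurs in $(L_x^*\otimes\mathcal H)^{\otimes n}$ with multiplicity $(\dim E/|K|+o(1))d^n$. So every class is ample.

For general $G$, an equivariant inclusion $\mathcal H\subset\mathcal H'$ sends tame families to tame families. By Proposition 5.3 it acts on phases. It preserves the invariants, by Proposition 7.2 and Lemma 7.1.

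Any representation containing $\mathbb C^2\oplus F\oplus F^*$, with $\mathbb C^2$ trivial and $F$ faithful, is ample. Given $L$, choose a finite-dimensional representation $E$ of $G$ whose restriction to $G_x$ contains $L_x$ for every $x$. This is possible because $X$ has finitely many cells. Then $L$ is ample once $\mathcal H'\supset E\otimes(\mathbb C^2\oplus F\oplus F^*)$. ∎

*Proof of Corollary 3.* For integer spin, $\mathcal H^{\otimes2}\supset\mathbb C\oplus\mathcal H$. So the tensor powers increase, and $\mathcal H^{\otimes4}\supset\mathbb C^2\oplus\mathcal H\oplus\mathcal H^*$. Thus $\mathcal H$ is ample. Since $H^2(BSO(3);\mathbb Z)=0$ and $H^3(BSO(3);\mathbb Z)=\mathbb Z/2$, there are two components. They are distinguished by whether $SO(3)$ acts on $\mathcal K$ with integer or half-integer spins.

For the spin-1 Heisenberg chain we use three recent results. They are preprints, the first is computer-assisted, and they are used nowhere else in this paper.

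1. Long even rings have a unique ground state and a uniform gap [OAI]. A weak\* limit is therefore a translation-invariant gapped ground state.
2. The infinite chain has only one translation-invariant ground state [T1, Theorem 2.1].
3. It has a rotation-invariant gapped ground state whose Ogata index, for the subgroup $\mathbb Z_2\times\mathbb Z_2$, is nontrivial [T2, §2].

By 1, 2 and Theorem B, the chain lies in $\mathcal G$ and its gap is stable. By 3, $\delta\ne0$. The AKLT chain also lies in $\mathcal G$ and has $\delta\ne0$ ([AKLT]; see [T2, §2]). Theorem A joins the two. ∎

## References

- [AKLT] I. Affleck, T. Kennedy, E. Lieb, H. Tasaki, *Valence bond ground states in isotropic quantum antiferromagnets*, Commun. Math. Phys. 115 (1988).
- [AS] M. Atiyah, G. Segal, *Twisted K-theory*, Ukr. Math. Bull. 1 (2004).
- [BDFJ] S. Bachmann, W. De Roeck, M. Fraas, T. Jappens, *A classification of G-charge Thouless pumps in 1D invertible states*, Commun. Math. Phys. 405 (2024).
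- [BHM] S. Bravyi, M. Hastings, S. Michalakis, *Topological quantum order: stability under local perturbations*, J. Math. Phys. 51 (2010).
- [BKR] O. Bratteli, A. Kishimoto, D. Robinson, *Ground states of quantum spin systems*, Commun. Math. Phys. 64 (1978).
- [BO] S. Bachmann, Y. Ogata, *C¹-classification of gapped parent Hamiltonians of quantum spin chains*, Commun. Math. Phys. 338 (2015).
- [CGW] X. Chen, Z.-C. Gu, X.-G. Wen, *Classification of gapped symmetric phases in one-dimensional spin systems*, Phys. Rev. B 83 (2011).
- [CHPZ] C.-F. Chen, H.-Y. Huang, J. Preskill, L. Zhou, *Local minima in quantum systems*, arXiv:2309.16596.
- [DCL] Z. Ding, C.-F. Chen, L. Lin, *Single-ancilla ground state preparation via Lindbladians*, Phys. Rev. Research 6 (2024).
- [DFC] W. De Roeck, M. Fraas, B. de O. Carvalho, *Pure gapped ground states of spin chains are short-range entangled*, arXiv:2511.14699.
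- [Dix] J. Dixmier, *C\*-algebras*, North-Holland, 1977.
- [EH] D. Evans, R. Høegh-Krohn, *Spectral properties of positive maps on C\*-algebras*, J. London Math. Soc. 17 (1978).
- [FNW] M. Fannes, B. Nachtergaele, R. Werner, *Finitely correlated pure states*, J. Funct. Anal. 120 (1994).
- [GSSV] L. Goller, A. Singh, D. Spiegel, M. Venuti, *Parametric and universal Thouless invariants in matrix product states*, arXiv:2611.21744.
- [KS] A. Kapustin, L. Spodyneiko, *Higher-dimensional generalizations of Berry curvature*, Phys. Rev. B 101 (2020).
- [KSY] A. Kapustin, N. Sopenko, B. Yang, *A classification of invertible phases of bosonic quantum lattice systems in one dimension*, J. Math. Phys. 62 (2021).
- [Ku] Y. Kubota, *Stable homotopy theory of invertible gapped quantum spin systems I*, arXiv:2503.12618.
- [Ma] T. Matsui, *The split property and the symmetry breaking of the quantum spin chain*, Commun. Math. Phys. 218 (2001).
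- [MZ] S. Michalakis, J. Zwolak, *Stability of frustration-free Hamiltonians*, Commun. Math. Phys. 322 (2013).
- [MZe] A. Majewski, B. Zegarlinski, *Quantum stochastic dynamics I*, Math. Phys. Electron. J. 1 (1995).
- [NSY] B. Nachtergaele, R. Sims, A. Young, *Quasi-locality bounds for quantum lattice systems I*, J. Math. Phys. 60 (2019).
- [O1] Y. Ogata, *A class of asymmetric gapped Hamiltonians on quantum spin chains and its characterization III*, Commun. Math. Phys. 352 (2017).
- [O2] Y. Ogata, *Classification of symmetry protected topological phases in quantum spin chains*, arXiv:2110.04671.
- [OAI] OpenAI, *The periodic spin-one Haldane gap*, preprint, September 2026, github.com/openai/math.
- [S+] D. Spiegel, M. Qi, D. Stephen, M. Hermele, M. Pflaum, A. Beaudry, *A classifying space for phases of matrix product states*, arXiv:2501.14241.
- [Sp] D. Spiegel, *A C\*-algebraic approach to parametrized quantum spin systems and their phases in one spatial dimension*, arXiv:2305.07951.
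- [SPC] N. Schuch, D. Pérez-García, I. Cirac, *Classifying quantum phases using matrix product states and PEPS*, arXiv:1010.3732.
- [T1] H. Tasaki, *On the uniqueness of translation-invariant ground states of the S=1 Heisenberg and J–D antiferromagnetic chains*, arXiv:2610.34330.
- [T2] H. Tasaki, *The equivalence of topological indices for U(1)⋊Z₂-symmetric quantum spin chains*, arXiv:2609.34119.
- [Tu] J.-L. Tu, *Groupoid cohomology and extensions*, Trans. Amer. Math. Soc. 358 (2006).
- [W] M. Weiss, *What does the classifying space of a category classify?*, Homology Homotopy Appl. 7 (2005).
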